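\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{defnc}[teo]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Real paths to infinity and the growth of solutions of second order ODEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every entire solution of a second order algebraic differential equation is bounded by $\exp\exp(|z|^c)$ for some $c$ and all large $z$. This settles the growth conjecture of Bank and Hayman for these solutions. The corresponding bound holds for meromorphic solutions as soon as one value is not taken too often. We also show that every entire solution of infinite order is obtained by solving two equations of first order, the second of which is linear.
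\end{abstract}

\maketitle

\noindent {\small AMS-Classification 34M05, 34M10, 30D35}

\section{Introduction}

This paper is concerned with the rate of growth of a function $f$, meromorphic on $\C$, that satisfies an equation
\begin{equation}\label{ode}
P(z,f,f',f'')=0 ,
\end{equation}
where $P$ is a non-zero polynomial with complex coefficients. No assumption is made on $P$. In particular, the other solutions of the equation may be multivalued. The work has two parts. In the first one we follow $f$ along suitable real paths until we reach points near which it is almost periodic. In the second one we turn this local information into an algebraic constraint.

As usual, $M(r,f)$, $T(r,f)$ and $N(r,a)$ denote the maximum modulus, the Nevanlinna characteristic and the integrated counting function of the $a$-points. Gol'dberg \cite{Go} proved that meromorphic solutions of first order algebraic equations have finite order. A conjecture recorded by Hayman \cite{Ha} asks for the bound $T(r,f)=O(\exp_{n-1}(r^c))$ for entire or meromorphic solutions of equations of order $n$, where $\exp_{n-1}$ is the iterated exponential. For $n=2$ it goes back to Bank.

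Bank \cite{Ba} proved the bound for $n=2$ under the assumption that $N(r,a)=O(\exp r^c)$ for {\it two} distinct values $a\in\C\cup\{\infty\}$. For an entire function, this still requires an estimate for the number of solutions of some equation $f=a$. Steinmetz \cite{St} proved the bound when $P$ is homogeneous in $f,f',f''$, and further special families are treated in \cite{Ha}, \cite{CNW}, \cite{HW}. To our knowledge, the question has remained open for entire solutions of a general equation (\ref{ode}). Our first result answers it.

\medskip
\noindent {\bf Theorem~A}. {\sl Let $f$ be an entire solution of (\ref{ode}). Then there is $c>0$ such that $\log M(r,f)\leq \exp (r^c)$ for all large $r$.}
\medskip

The form of the estimate is optimal, since $\exp\exp(z^m)$ satisfies an equation of second order for every $m$. Theorem~A is a special case of the next statement, which reduces Bank's two values to one.

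\medskip
\noindent {\bf Theorem~A'}. {\sl Let $f$ be a meromorphic solution of (\ref{ode}). Suppose that $N(r,a)=O(\exp r^{c})$ for one value $a\in\C\cup\{\infty\}$ and some $c>0$. Then $T(r,f)=O(\exp r^{c'})$ for some $c'>0$.}
\medskip

Both statements come from a description of the rapidly growing solutions. Set $\K=\C(z,f,f',f'',\ldots)$.

\medskip
\noindent {\bf Theorem~B}. {\sl Let $f$ be a solution of (\ref{ode}) of infinite order. Suppose that $f$ is entire or, more generally, that its poles have finite exponent of convergence. Then there is a differential field $\K_0$, with $\C(z)\subset\K_0\subset\K$ and of transcendence degree $1$ over $\C(z)$, such that:
\begin{enumerate}
\item $f$ satisfies a linear homogeneous differential equation with coefficients in $\K_0$.
\item There are an extension $\K_1$ of $\K_0$ of degree at most $2$ and an element $E\in\K\K_1$ such that
$$
E'=a_1E+a_0,\qquad f=\sum_j c_jE^j ,
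$$
where the sum is finite and $a_0,a_1,c_j\in\K_1$. Negative powers of $E$ occur only if $a_0=0$.
\end{enumerate}}

Every element of $\K_0$ satisfies a first order algebraic equation and hence has finite order. Thus an entire solution of (\ref{ode}) that does not arise from such a tower of first order equations has finite order. Both features of item~(2) are illustrated by simple examples. For $f=\cos (e^z)$ we may take $\K_0=\C(z,e^{2z})$, $\K_1=\C(z,e^z)$ and $E=\exp(ie^z)$. The solutions of $f'=e^zf+1$ exhibit the inhomogeneous term.

For autonomous equations, Guillot \cite{Gu} studied single-valued solutions through the geometry of vector fields on surfaces. Equation (\ref{ode}) defines a vector field on a threefold, and our argument uses no reduction of its singularities. We do not prove the conjecture for $n\geq3$, nor for those meromorphic solutions of (\ref{ode}) to which Theorem~A' does not apply. These cases are discussed in the Appendix.

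\section{Overview of methods and background material}

\subsection{Methods}

The starting point is an idea of Rebelo and Reis \cite{RR}. They equip the leaves of a polynomial vector field with the Abelian form given by the logarithmic derivative of the distance to the pole divisor. They then follow the real trajectories of this form, or trajectories making a fixed acute angle with them. Along these paths the distance contracts exponentially, so that the total time is finite as long as the singular points are avoided. This is incompatible with the solution being defined for all time.

In our setting the divisor is $\{f=\infty\}$, the Abelian form is $d\log f$, and the time-form is $dz=d\log f/g$, where
$$
g=f'/f .
$$
The solutions of interest to us stay near the point $f=g=\infty$, so that the theorems of \cite{RR} do not apply directly. Their argument, however, can be carried out near this point. It shows that $g$ varies slowly there (Section~3). The freedom to choose the angle is essential, because it allows us to steer away from the region where $g$ is small.

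In Section~4 we descend to points where $|f|$ is only a fixed power of $|g|$, and we rescale by $g$. In Section~5 we follow the orthogonal trajectories, which are the level curves of $|f|$. They give rise to a return map close to the identity. Combined with a growth estimate, this shows that $f$ is, to all orders in $1/g$, a trigonometric polynomial with slowly varying coefficients. Rotating its phase defines a derivation on $\K$, and $\K_0$ is the field of constants of this derivation (Section~6).

Several classical tools are used along the way. Lemma~\ref{wv} is a local form of Wiman--Valiron theory, in the spirit of \cite{Ma}, \cite{BRS}. The choice of base points in Section~4 is of Brody--Zalcman type; rescaling was applied to algebraic differential equations in \cite{Be}. The valued field of Section~5 is a version of Robinson's field of asymptotic numbers \cite{LR}.

\subsection{Points of maximum modulus}

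\begin{lema}\label{wv}
Let $F$ be holomorphic for $|z-a|<e^{s_0+3}$. Set $B(s)=\log\max_{|z-a|=e^s}|F|$ and let $\nu(s)$ be the right derivative of this convex function. Suppose that $B(s_0)\geq0$ and that $\nu_0=\nu(s_0)$ is large. Then the following holds for $s\in[s_0+1,s_0+2]$ outside a set of measure $O(\nu_0^{-1/8})$. If $|z-a|=e^s$, $|F(z)|=e^{B(s)}$ and $\nu=\nu(s)$, then
$$
\frac{F'(z)}{F(z)}=\frac{\nu}{z-a},\qquad
\frac{F^{(j)}(z)}{F(z)}=\Big(\frac{\nu}{z-a}\Big)^j\big(1+O_j(\nu^{-1/4})\big),
$$
and $\log|F(z)|\geq \nu^{1/4}/2$. The implied constants do not depend on $F$.
\end{lema}

\begin{proof}
The measure $\mu=d(-\nu^{-1/8})$ on $(s_0,s_0+3)$ has mass at most $\nu_0^{-1/8}$. By the weak type maximal inequality, outside a set of measure $O(\nu_0^{-1/8})$ we have $\mu([s-h,s+h])\leq h$ for every $h>0$. Fix such an $s$ and take $h=\nu^{-3/4}$. Then $\nu(\cdot)$ is continuous at $s$, and $\nu(s')=\nu+O(\nu^{3/8})$ for $|s'-s|\leq h$. Hence
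$$
B(s')=B(s)+\nu\,(s'-s)+O(\nu^{-3/8}) .
$$
The choice $s'=s-h$ gives the last assertion.

The function $H(\tau)=F(a+(z-a)e^\tau)e^{-\nu\tau}/F(z)$ is bounded by $2$ for $|\tau|\leq h$, and $H(0)=1$. Since $B$ is differentiable at $s$, we have $\log|H(\tau)|\leq o(|\tau|)$, so that $H'(0)=0$. Cauchy's inequalities give $H^{(j)}(0)=O_j(\nu^{3j/4})$. The remaining formulas follow by differentiating $e^{\nu\tau}H(\tau)$.
\end{proof}

To treat all three theorems at once, let $\Lambda(r)$ be either $r$ or $\exp(r^c)$ with $c>0$. A function of $r$ is {\it moderate} if it is $O(\Lambda(r)^m)$ for some $m$. Until Section~6.2 we make the following assumption.

\medskip
\noindent {\bf (H)} The solution $f$ of (\ref{ode}) is a quotient $F_1/F_0$ of entire functions, where $\log M(r,F_0)$ is moderate and $\log M(r,F_1)$ is not.
\medskip

Under (H), $f$ has infinite order. By Gol'dberg's theorem, $f$ and $f'$ are then algebraically independent over $\C(z)$. Consequently $\K=\C(z,f,f',f'')$ has transcendence degree $2$ over $\C(z)$.

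By Jensen's formula, the number of poles of $f$ in $|z|\leq r$ is moderate. We shall also use a standard consequence of the Poisson--Jensen formula. Let $p_1,p_2,\ldots$ be the zeros of $F_0$, ordered by modulus. If $\big|r-|p_j|\big|\geq j^{-2}$ for all $j$, then $\log|F_0|$ and each $F_0^{(l)}/F_0$ are moderate on $|z|=r$. The excluded radii form a set of finite measure.

\begin{defnc}
A sequence $z_n\to\infty$ is {\rm fast} if
$$
\log|g(z_n)|/\log\Lambda(|z_n|)\to\infty .
$$
A fast sequence is {\rm flat} if $\log|f|\geq|g|^{1/20}$ and $|g'|\leq|g|^{2-1/20}$ at its points.
\end{defnc}

Assertions about sequences are meant for large $n$. We pass to subsequences freely, and we often omit the index $n$.

\begin{lema}\label{flat}
Let $X\subset(0,\infty)$ have finite measure. There is a flat sequence with $|z_n|\notin X$ along which $\log|f|\leq|z|^2|g|$ and $f^{(j)}/f=g^j(1+o(1))$ for every $j$.
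\end{lema}

\begin{proof}
Apply Lemma~\ref{wv} to $F_1$ with $a=0$. Since $B(s)\leq B(0)+s\nu(s)$ for $s\geq0$, the function $\nu(\log r)$ is not moderate. Choose $s_n\to\infty$ with $\log\nu(s_n)/\log\Lambda(e^{s_n})\to\infty$. Then choose $s\in[s_n+1,s_n+2]$ so as to avoid the exceptional set of Lemma~\ref{wv}, the radii excluded for $F_0$, and the radii in $X$.

At the resulting point $z_n$, all moderate quantities are at most $\nu^{o(1)}$. Leibniz's rule gives $f^{(j)}/f=(\nu/z)^j(1+O_j(\nu^{-1/4}))$, and moreover $\log|f|=B(s)+O(\nu^{o(1)})$. All the assertions follow, using $g'=f''/f-g^2$.
\end{proof}

\section{The equation near the divisor $\{f=\infty\}$}

Set $y=1/f$. There is an irreducible polynomial $Q(z,y,g,p)$, of positive degree in $p$, that vanishes when $y,g,p$ are replaced by $1/f$, $f'/f$ and $(f'/f)'$. The polynomial $Q_0=Q|_{y=0}$ is not zero. For a large number $k$, consider the region
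$$
\Omega=\{(z,y,g)\in\C^3\;;\;|z|\geq k,\ |g|\geq|z|^k,\ |y|\leq|g|^{-k}\}.
$$

\begin{lema}\label{newton}
There are finitely many multivalued monomials $\psi=c\,z^\beta g^\alpha$, with $c\in\C^*$ and $\alpha,\beta\in\Q$, having the following property. Let $\eta>0$ be given and let $k$ be large enough. If $(z,y,g)\in\Omega$, $Q(z,y,g,p)=0$ and $1\leq|p|\leq|g|^3$, then $|p/\psi-1|<\eta$ for a determination of one of these monomials.
\end{lema}

\begin{proof}
Consider a sequence of such points with $k\to\infty$. Along it $Q-Q_0\to0$, so that $Q_0\to0$, while every monomial $z^lg^ip^j$ has modulus at least $1$. After passing to a subsequence, the ratios of the monomials of $Q_0$ converge in the Riemann sphere. At least two of these monomials have maximal order of magnitude.

Two such monomials have different exponents $j$, because $|z|^l|g|^i$ stays away from both $0$ and $\infty$ only when $l=i=0$. Therefore $|p|$ is comparable to $|z|^\beta|g|^\alpha$, where $(\alpha,\beta)$ belongs to a finite set depending only on $Q_0$. Up to a common factor, the maximal monomials are powers of $p/(z^\beta g^\alpha)$. This quotient thus subconverges to a non-zero root of a polynomial whose coefficients are taken from $Q_0$. There are finitely many such roots, and the lemma follows by contradiction.
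\end{proof}

Fix an integer $b>1+\max|\beta|$ and a number $\kappa>2+2\max|c|$. Fix $\eta\leq1/100$ so small that the ratio of two distinct determinations with the same $(\alpha,\beta)$ is at distance more than $10\eta$ from $1$. Finally, fix $k>b+\kappa$ so large that Lemma~\ref{newton} holds together with the following statements.

\begin{itemize}
\item[(i)] No root $p$ over $\Omega$ satisfies $|p|=|z|^b|g|$ or $|p|=\kappa|g|/|z|$.
\item[(ii)] A root with $|z|^b|g|<|p|\leq|g|^3$ is approximated by a monomial with $\alpha>1$. A root with $\kappa|g|/|z|<|p|\leq|z|^b|g|$ is approximated by a monomial with $\alpha=1$ and $\beta>-1$.
\item[(iii)] Let a root vary continuously over a path in $\Omega$. If $|p/\psi-1|<\eta$ at the initial point, with $1\leq\alpha<2$, then this inequality persists for the continuation of $\psi$.
\item[(iv)] The leading coefficient and the discriminant of $Q$ with respect to $p$ do not vanish on $\Omega\setminus\{y=0\}$.
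\end{itemize}

Such a $k$ exists. Indeed, as $k\to\infty$, the ratio of two monomials with different $(\alpha,\beta)$ tends to $0$ or to $\infty$ uniformly on $\Omega$. Together with Lemma~\ref{newton}, this gives (i) and (ii). It also shows that a root as in (iii) cannot satisfy $|p/\psi-1|=\eta$, which gives (iii). For (iv), select in a given non-zero polynomial the lowest power of $y$, then the highest power of $g$, and then the highest power of $z$. The selected term dominates the sum of the others on $\Omega\setminus\{y=0\}$.

\begin{defnc}
A point $z$, which is neither a zero nor a pole of $f$, is {\rm high} if $(z,1/f(z),g(z))\in\Omega$. A high point is {\rm slow} if $|g'(z)|\leq|z|^b|g(z)|$. A slow point is a {\rm border point} if $|f(z)|=|g(z)|^k$.
\end{defnc}

The slow points form a closed set, since $g'/g$ tends to infinity at a pole of $f$. Along a path of slow points we have
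\begin{equation}\label{slow}
|d\log g|\leq|z|^b\,|dz| .
\end{equation}
Item (i) yields the following {\it exit principle}. Suppose that a path starts at a slow point and does not consist entirely of high points. Then its maximal initial arc of high points is closed and consists of slow points. If $|z|>k$ and $|g|>|z|^k$ at the end of this arc, then this end is a border point.

The next proposition is our version of the time estimate of \cite{RR}.

\begin{prop}\label{time}
The points of a flat sequence are slow.
\end{prop}

\begin{proof}
These points are clearly high. Suppose that they are not slow, and set $G=|g(z_n)|$. By (ii), $g'(z_n)$ is approximated by a monomial $\psi=cz^\beta g^\alpha$ with $\alpha>1$, which we may take independent of $n$. Since $|z_n|=G^{o(1)}$ and $|g'(z_n)|\leq G^{2-1/20}$, we also have $\alpha<2$.

Set $W=g^{2-\alpha}$ and $A=(2-\alpha)cz_n^\beta$, with the determinations occurring in $\psi$, and let $W_0=W(z_n)$. Choose $\vartheta=\pm\pi/4$ so that the angle between $e^{i\vartheta}A$ and $W_0$ is at most $3\pi/4$. Consider the real path defined by
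$$
\frac{dz}{ds}=\frac{e^{i\vartheta}}{g(z)},\qquad z(0)=z_n .
$$
Along it $|f|=|f(z_n)|e^{s/\sqrt2}$.

As long as the path consists of high points and stays in $|z-z_n|\leq1$, item (iii) gives
$$
\frac{dW}{ds}=(2-\alpha)e^{i\vartheta}\frac{g'}{g^\alpha}=e^{i\vartheta}A\,(1+\delta(s)),\qquad|\delta(s)|\leq2\eta .
$$
By the choice of $\vartheta$, it follows that
$$
\tfrac13\,(|W_0|+|A|s)\leq|W|\leq|W_0|+2|A|s .
$$
Set $\sigma=1/(2-\alpha)>1$. Since $|A|=G^{o(1)}$ and $|W_0|=G^{2-\alpha}$, we obtain $3^{-\sigma}G\leq|g|\leq G(1+s)^\sigma$. The length of the path is at most
$$
\int_0^\infty\frac{3^\sigma\,ds}{(|W_0|+|A|s)^\sigma}=O\big(G^{1-\alpha}/|A|\big)=o(1).
$$
Furthermore $\log|f|\geq G^{1/20}+s/\sqrt2>k\log|g|$. Hence $|z-z_n|<1$ and all the inequalities defining high points remain strict, so that the path exists for every $s\geq0$.

The path has finite length and $|f|\to\infty$ along it. It must therefore converge to a pole of $f$. But near a pole $|g'|$ is comparable to $|g|^2$, whereas along the path it is comparable to $|g|^\alpha$. This is a contradiction.
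\end{proof}

\section{Renormalization at the border}

We first descend from the points of Lemma~\ref{flat} to the border, keeping $g$ large.

\begin{lema}\label{border}
There is a fast sequence of border points $z_n$ such that $f$ has no pole within distance $|g(z_n)|^{-1/4}$ of $z_n$.
\end{lema}

\begin{proof}
Start with a sequence given by Lemma~\ref{flat}. Its points are slow by Proposition~\ref{time}. Write $r=|z_n|$ and $G=|g(z_n)|$.

Suppose first that $|g'|\leq\kappa|g|/|z|$ at $z_n$. Follow the segment from $z_n$ to the origin. By (i), this inequality persists on the initial arc of high points. On this arc we thus have $|g|\geq Gr^{-\kappa}>r^k$. The end of the arc tends to infinity with $n$, because $g$ is bounded on compact sets of slow points. By the exit principle, these ends form a fast sequence of border points.

In the remaining case, $g'(z_n)$ is approximated by $cz^\beta g$ with $\beta>-1$. Set $A=cz_n^\beta$ and consider the segment
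$$
z(s)=z_n+(1+i)s/A,\qquad0\leq s\leq s_1=2(b+2)\log r .
$$
Its length is $o(r)$. On its initial arc of high points we have $g'/g=A(1+\delta)$ with $|\delta|\leq2\eta$. Hence both $\log|g|$ and $\arg g$ increase with derivative at least $0.9$, and $\int_0^s|dg|\leq2|g(z(s))|$. Integration of $d\log f=dg/(A(1+\delta))$ gives
$$
\Big|\log\frac{f(z(s))}{f(z_n)}-\frac{g(z(s))-g(z_n)}{A}\Big|\leq\frac{|g(z(s))|}{10|A|}.
$$
Suppose that the whole segment is high. Then $g(z(s))/A$ is real and negative for some $s\in[s_1-7,s_1]$, and its modulus exceeds $r^3G$. Since $\log|f(z_n)|\leq r^2G$, we obtain $|f(z(s))|<1$, which is absurd. Thus the segment leaves the set of high points. It does so at a border point where $|g|\geq G$ and $|z|\sim r$.

In both cases we have found a fast sequence of border points. Let $z_n$, $r$ and $G$ now refer to this sequence. At a slow point, the derivative of $\log f-k\log g$ is $g-kg'/g$. Because of (\ref{slow}), we can therefore follow the curve $|f|=|g|^k$ from $z_n$ for a length $G^{-1/8}$. The resulting arc consists of border points, and on it $g=g(z_n)(1+o(1))$. Its direction is almost constant, so that its diameter is at least $G^{-1/8}/2$. The number of poles in $|z|\leq2r$ is at most $G^{o(1)}$. The discs of radius $2G^{-1/4}$ about these poles cannot cover the arc, and the lemma follows.
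\end{proof}

\begin{prop}\label{select}
There is a fast sequence of border points $z_n$ with the following properties. Set
$$
g_n=g(z_n),\qquad G=|g_n|,\qquad R=G^{1/3},\qquad x=g_n(z-z_n).
$$
\begin{itemize}
\item[(a)] The points with $\re x\geq1$ and $|x|\leq3R$ are slow. On this set, $g=g_n(1+O(G^{-3/5}))$ and $f=f(z_n)e^{x+o(1)}$.
\item[(b)] On the whole disc $|x|\leq3R$, the function $f$ is holomorphic and $\log|f|\leq400R$.
\end{itemize}
\end{prop}

\begin{proof}
Start with a point given by Lemma~\ref{border}. Suppose that there is a border point within distance $G^{-1/2}$ at which $|g|\geq2G$. We then move to this point, update $G$ and repeat. The total displacement is at most four times the initial value of $G^{-1/2}$. Hence we stay in a compact disc without poles, on which $|f|$ is bounded. Since $|f|=|g|^k$ at border points, the process stops. We obtain a fast sequence satisfying:

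\smallskip
\noindent $(*)$ {\it Within distance $G^{-1/2}$ of $z_n$ there is no pole of $f$, and no border point with $|g|\geq2G$.}
\smallskip

Consider a path of slow points starting at $z_n$, of length $O(R)$ in the coordinate $x$. By (\ref{slow}), along this path
$$
\log(g/g_n)=O(|z_n|^bG^{-2/3})=O(G^{-3/5}),
$$
and therefore $\log(f/f(z_n))=x+o(1)$. On the segment $0\leq x\leq1$, the function $\log|f|-k\log|g|$ has derivative $1+o(1)$ as long as the points are slow. Hence this segment is slow. Next, follow a segment from $x=1$ to any point of the set in (a). On its initial slow arc we have $\log|f|-k\log|g|\geq1-o(1)$. By the exit principle the entire segment is slow, and (a) follows.

For (b), apply Lemma~\ref{wv} to $f$, with the center $a$ given by $x=2R$ and with $e^{s_0}=5R/G$. By (a), we have $0\leq B(s_0-\log5)\leq4R$. We claim that $\nu(s_0)<200R$.

Otherwise, Lemma~\ref{wv} provides a point $z'$ such that
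$$
5R/G\leq|z'-a|\leq37R/G,\qquad|g(z')|=\nu/|z'-a|>5G .
$$
In particular $\nu\geq|g(z')|^{1/3}$, so that the points $z'$ form a flat sequence. They are slow by Proposition~\ref{time}. The segment from $z'$ to $z_n$ has length at most $39G^{-2/3}$. By (\ref{slow}), $|g|>4G$ on its initial arc of high points. Since $|g(z_n)|=G$, this arc ends before $z_n$, and it ends at a border point. This contradicts $(*)$ and proves the claim.

By convexity, $B(s_0)\leq4R+200R\log5\leq400R$. The disc $|x-2R|\leq5R$ contains the disc $|x|\leq3R$, so (b) is proved.
\end{proof}

\section{The return map and its consequences}

\subsection{Approximate periodicity}

Keep the notation of Proposition~\ref{select}. Set $q=(\deg_pQ)!$ and $\varepsilon=G^{-2/5}$. Let $z_*$ be the point where $x=k+q$, and define
$$
\varphi(\zeta)=\frac{f(z_*+q\zeta/g_n)}{f(z_*)},\qquad\Delta\varphi(\zeta)=\varphi(\zeta+2\pi i)-\varphi(\zeta).
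$$
The function $\varphi$ is holomorphic and bounded by $e^{400R}$ for $|\zeta|\leq2R/q$. Moreover $\varphi\to e^{q\zeta}$ uniformly for $|\zeta|\leq1$.

\begin{prop}\label{periodic}
Set $C=802q$. For every $m\geq0$ there is a constant $C_m$ such that, for large $n$,
$$
|\Delta^m\varphi(\zeta)|\leq C_m\,\varepsilon^me^{C|\zeta|}\qquad\text{whenever }|\zeta|\leq R/q .
$$
\end{prop}

\begin{proof}
The polydisc $\{|z-z_n|<1,\ |g-g_n|<G/2,\ |y|<(2G)^{-k}\}$ lies in $\Omega$. By (iv), the roots of $Q$ form an unramified covering of the complement of $\{y=0\}$ in this polydisc. Each root is thus a single-valued function of $(z,g,y^{1/q})$. Let $\Psi$ be the root that agrees with $g'$ along the solution near $z_*$. By (i), $|\Psi|\leq|z|^b|g|$ everywhere.

Introduce the variables
$$
U=\big(yf(z_*)\big)^{1/q},\qquad v=(g/g_n-1)/\varepsilon,\qquad w=z-z_n ,
$$
with $U=1$ on the solution at $z_*$. Since $|f(z_*)|=G^ke^{k+q+o(1)}$, the function $\Psi$ is defined for $0<|U|<2$, $|v|<1$, $|w|<1$. In the time $\zeta$, the equation becomes
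$$
\frac{dU}{d\zeta}=-(1+\varepsilon v)U,\qquad\frac{dv}{d\zeta}=\frac{q\Psi}{\varepsilon g_n^2},\qquad\frac{dw}{d\zeta}=\frac q{g_n}.
$$
This vector field is $-U\,\partial/\partial U+O(\varepsilon)$, uniformly on the domain in question. The unperturbed flow preserves $|U|$ in imaginary time and has period $2\pi i$. Therefore the time-$2\pi i$ map $\Phi$ is defined and holomorphic on
$$
D=\{1/2<|U|<3/2,\ |v|<1/2,\ |w|<1/2\},
$$
where it satisfies $\Phi={\rm id}+O(\varepsilon)$.

By Cauchy's inequalities, the operator $h\mapsto h\circ\Phi-h$ multiplies the supremum norm by $O(\varepsilon)$, provided that the domain is shrunk by a fixed amount. Applying it $m$ times to $U^{-q}$, we obtain a function that is $O_m(\varepsilon^m)$ on $D'=\{3/4<|U|<5/4,\ |v|<1/4,\ |w|<1/4\}$.

By Proposition~\ref{select}(a), our solution stays in $D'$ for purely imaginary $\zeta$ with $|\zeta|\leq2R/q$. Along it $\varphi=U^{-q}$. Hence there is $C_m\geq1$ such that the subharmonic function
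$$
u=\log\big(|\Delta^m\varphi|/(C_m\varepsilon^m)\big)
$$
is non-positive on the vertical diameter of the disc $|\zeta|\leq R/q$. On the whole disc we have $|\Delta^m\varphi|\leq2^me^{400R}$, so that $u\leq401R$ for large $n$. In either half of this disc, the harmonic measure of the circular arc, seen from $\zeta$, is at most $(4/\pi)\arctan(q|\zeta|/R)\leq2q|\zeta|/R$. Therefore $u(\zeta)\leq802q|\zeta|$.
\end{proof}

\subsection{A finite Fourier expansion}

Fix a non-principal ultrafilter on the set of indices $n$. Consider the ring of complex sequences $a=(a_n)$ that are bounded by some power of $G=G_n$. On it, the limit along the ultrafilter
$$
\|a\|=\lim|a_n|^{1/\log G}
$$
defines a multiplicative ultrametric seminorm. The quotient by its kernel is a valued field, and we denote its completion by $\F$. The class of a sequence is written $[a_n]$. Non-zero complex constants have norm $1$, whereas $\|[g_n]\|=e$ and $\|[\varepsilon]\|=e^{-2/5}$.

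Set $\rho=e^{1/5}$. Let $\mathcal A$ be the ring of series $\sum a_l\zeta^l\in\F[[\zeta]]$ with $\|a_l\|\rho^l\to0$. The Gauss norm $\max_l\|a_l\|\rho^l$ is multiplicative, and so it extends to the field of fractions $L$ of $\mathcal A$. For $c\in L^*$ we have
\begin{equation}\label{logder}
\Big\|\frac1c\,\frac{dc}{d\zeta}\Big\|\leq\frac1\rho<1 .
\end{equation}
It follows that the formal series $Y=e^\zeta$ is transcendental over $L$. Indeed, if it were algebraic of degree $d$, its field norm down to $L$ would have logarithmic derivative $d$, and $\|d\|=1$.

\begin{prop}\label{fourier}
There are an integer $J$ and elements $c_j\in\mathcal A$ such that
$$
\sum_{l\geq0}\,[\varphi^{(l)}(0)]\,\frac{\zeta^l}{l!}=\sum_{|j|\leq J}c_jY^j .
$$
Moreover $c_j\neq0$ for some $j\neq0$.
\end{prop}

\begin{proof}
Proposition~\ref{periodic} and Cauchy's inequality on the circle of radius $l/C$ give
\begin{equation}\label{coef}
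|(\Delta^m\varphi)^{(l)}(0)|\leq C_m\,\varepsilon^m(eC)^l\qquad\text{for }0\leq l\leq R/q .
\end{equation}
Fix an integer $J\geq4eC$. Let $\mathcal O$ be the ring of functions $u(\lambda)=\sum u_l\lambda^l$ holomorphic on a neighborhood of the disc $|\lambda|\leq J+1/2$. Let $\tilde\varphi$ be the Taylor polynomial of $\varphi$ of degree $\lfloor R/q\rfloor$, and define
$$
\ell_n(u)=\sum_{l\leq R/q}u_l\,\varphi^{(l)}(0)=\big(u(d/d\zeta)\,\tilde\varphi\big)(0).
$$
By (\ref{coef}) with $m=0$,
\begin{equation}\label{bounded}
|\ell_n(u)|\leq2C_0\max_{|\lambda|=2eC}|u| .
\end{equation}
Set $\omega(\lambda)=e^{2\pi i\lambda}-1$. We claim that, for fixed $u\in\mathcal O$ and fixed $m$,
\begin{equation}\label{small}
\ell_n(u\,\omega^m)=O(\varepsilon^m).
\end{equation}

To see this, note that $\ell_n(\lambda^l\omega^m)=(\Delta^m\tilde\varphi)^{(l)}(0)$. Since $|\varphi|\leq e^{400R}$ on the disc of radius $R/q$, we have $|\varphi-\tilde\varphi|\leq e^{-R}$ on any fixed disc, for large $n$. Set $l_0=\lfloor(\log G)^2\rfloor$. For $l\leq l_0$, replacing $\tilde\varphi$ by $\varphi$ thus creates an error of at most $2^m\,l!\,e^{-R}\leq\varepsilon^m$. Together with (\ref{coef}), this shows that the terms of $u$ of degree at most $l_0$ contribute $O(\varepsilon^m)$. The sum of the other terms is $O(2^{-l_0})$ on $|\lambda|=2eC$. By (\ref{bounded}), its contribution is also $O(\varepsilon^m)$. This proves (\ref{small}).

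The $\C$-linear map $\ell=[\ell_n]:\mathcal O\to\F$ therefore satisfies $\|\ell(u\omega^m)\|\leq e^{-2m/5}$ for all $u$ and $m$. Hence it extends continuously to the $\omega$-adic completion of $\mathcal O$. The zeros of $\omega$ are the integers, and they are simple. This completion is thus $\prod_{|j|\leq J}\C[[\lambda-j]]$.

Let $c_{j,i}$ be the value of $\ell$ on the element that equals $(\lambda-j)^i$ in the $j$-th factor and zero in the others. Then $\|c_{j,i}\|\leq e^{-2i/5}$, so that $c_j=\sum_ic_{j,i}\zeta^i/i!$ belongs to $\mathcal A$. Besides,
$$
[\varphi^{(l)}(0)]=\ell(\lambda^l)=\sum_{|j|\leq J}\sum_{i=0}^l\binom li\,j^{\,l-i}c_{j,i},
$$
which is the required identity.

Finally, $\varphi^{(l)}(0)\to q^l$ for each $l$. All the coefficients of the series in the statement therefore have norm $1$. This series does not belong to $\mathcal A$, and the last assertion follows.
\end{proof}

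Set $\gamma=[g_n/q]$, so that $\|\gamma\|=e$. We equip $L(Y)$ with the derivation $\gamma\,d/d\zeta$. It preserves $L$ and sends $Y$ to $\gamma Y$.

\begin{prop}\label{embed}
There is an embedding of differential fields $\iota:\K\to L(Y)$ such that $\iota(\C(z))\subset L$, and $\iota(f)$ is a Laurent polynomial in $Y$ that does not belong to $L$.
\end{prop}

\begin{proof}
For $h$ in the ring $\mathcal R=\C[z,f,f',f'',\ldots]$, set
$$
\iota(h)=\sum_{l\geq0}\,[h^{(l)}(z_*)]\,\frac{(\zeta/\gamma)^l}{l!}.
$$
This makes sense because $z_*$ and each $f^{(l)}(z_*)$ are bounded by powers of $G$. The map $\iota$ is a homomorphism of differential rings. Since $\|[f(z_*)]\|=e^k\neq0$, Proposition~\ref{fourier} shows that $\iota(f)$ has the stated form. Since $z_*\to\infty$ and $|z_*|=G^{o(1)}$, every non-zero element of $\C[z]$ is sent to an element of $\mathcal A$ of norm $1$. In particular $\iota(\mathcal R)\subset L[Y,Y^{-1}]$.

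It remains to show that $\iota$ is injective. As $\mathcal R$ is algebraic over $\C[z,f,f']$, a non-zero kernel would contain a non-zero polynomial $H(z,f,f')$. Let $H_d$ be its homogeneous part of highest degree $d$ in $(f,f')$.

Let $cY^j$ be the highest term of $\iota(f)$ if its exponent is positive, and the lowest term otherwise. Thus $j\neq0$. The corresponding term of $\iota(f')$ is $\sigma cY^j$, where
$$
\sigma=\gamma\,\big(j+c^{-1}dc/d\zeta\big).
$$
By (\ref{logder}), $\|\sigma\|=e$. The coefficient of $Y^{jd}$ in $\iota(H)$ is $c^dH_d(\iota(z),1,\sigma)$. It is not zero, because $H_d(\iota(z),1,\sigma)$ is a non-trivial polynomial in $\sigma$ whose non-zero coefficients all have norm $1$. This contradiction completes the proof.
\end{proof}

\section{Applications to the growth of solutions}

\subsection{The intermediate field}

\begin{teo}\label{main}
Under assumption {\rm (H)}, all the conclusions of Theorem~B hold.
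\end{teo}

\begin{proof}
Identify $\K$ with its image in $L(Y)$. The $L$-linear derivation $\theta=Y\partial/\partial Y$ of $L(Y)$ commutes with differentiation. Its field of constants is $L$, and $\theta f\neq0$. Set
$$
\K_0=\K\cap L,\qquad V=\K\cap\sum_{|j|\leq J}LY^j .
$$
Then $\K_0$ is a differential field containing $\C(z)$, and it is algebraically closed in $\K$. Its transcendence degree over $\C(z)$ is at most $1$, since $f\notin\K_0$. The $\K_0$-vector space $V$ contains $f$ and all its derivatives. It is annihilated by the operator $\chi=\prod_{|j|\leq J}(\theta-j)$, of order $m=2J+1$.

Note that $V$ has infinite dimension over $\C(z)$. Otherwise $f$ would satisfy a linear equation with rational coefficients, and the meromorphic solutions of such an equation have finite order. Note also that the elements of $\K$ that are algebraic over $\C(z)$ are rational, being meromorphic on $\C$.

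Let $\partial_1,\partial_2$ be the $\C(z)$-linear derivations of $\K$ dual to the transcendence basis $f,f'$. They commute, and their common constants form the field $\C(z)$. On $\K$ we have
$$
\theta=(\theta f)\,(\partial_1+\tau\partial_2),\qquad\tau=\theta(f')/\theta(f)\in L(Y).
$$

\noindent {\it Claim}. The slope $\tau$ belongs to $\K$.

\smallskip
\noindent {\it Proof of the Claim}. Suppose that it does not. The restriction of $(\theta f)^{-m}\chi$ to $\K$ is a differential operator in $\partial_1,\partial_2$. It has coefficients in $L(Y)$ and principal symbol $(X_1+\tau X_2)^m$. Apply an arbitrary $\K$-linear form $\pi:L(Y)\to\K$ to its coefficients. We obtain an operator with coefficients in $\K$ that annihilates $V$, and whose part of order $m$ is $\pi\big((X_1+\tau X_2)^m\big)$.

Let $(x_1,x_2)\in\overline\K^{\,2}$ be a common zero of all these binary forms. Then $(1\otimes x_1+\tau\otimes x_2)^m=0$ in $L(Y)\otimes_\K\overline\K$. This ring is reduced because the characteristic is zero. Since $1$ and $\tau$ are linearly independent over $\K$, it follows that $x_1=x_2=0$.

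By the Nullstellensatz, the binary forms in question generate an ideal containing all monomials of some degree $m'$. Hence, for $h\in V$, the partial derivatives of order $m'$ are $\K$-linear combinations of those of lower order, with coefficients independent of $h$. The vector $\mathbf h$ formed by the derivatives of order less than $m'$ thus satisfies a fixed system $\partial_i\mathbf h=A_i\mathbf h$, $i=1,2$, with matrices $A_i$ over $\K$. The solutions of such a system form a finite-dimensional space over the common constants. This contradicts $\dim_{\C(z)}V=\infty$ and proves the Claim.

\smallskip
By the Claim, the derivation $\theta/\theta f$ of $L(Y)$ preserves $\K$. Its constants are $L$ in $L(Y)$, and $\K_0$ in $\K$. The Wronskian criterion then shows that elements of $\K$ that are linearly dependent over $L$ are already linearly dependent over $\K_0$. In other words, $\K$ and $L$ are linearly disjoint over $\K_0$. In particular $\dim_{\K_0}V\leq2J+1$. This proves item~(1) of Theorem~B. It also shows that $\K_0\neq\C(z)$, so that $\K_0$ has transcendence degree $1$ over $\C(z)$.

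For item~(2), let $\Gamma$ be the smooth projective curve over $\K_0$ with function field $\K$. It is geometrically irreducible. By linear disjointness, the inclusion $\K\subset L(Y)$ defines a surjective morphism from the projective line with coordinate $Y$ onto $\Gamma$, over $\overline L$. Thus $\Gamma$ has genus zero. The preimages of the poles of $f$ on $\Gamma$ lie in $\{Y=0,\infty\}$, so there are either one or two such poles. They are rational over an extension $\K_1\subset\overline L$ of $\K_0$ of degree at most $2$.

Choose a coordinate $E$ on $\Gamma$ over $\K_1$ for which these poles are $E=\infty$, or $E=0$ and $E=\infty$. In the case of two poles, $f\in\K_1[E,E^{-1}]$ and $E$ is a monomial in $Y$. Hence $E'/E\in\overline L\cap\K_1(E)=\K_1$. In the case of one pole, $f\in\K_1[E]$ and $E$ is a Laurent polynomial in $Y$. Then $E'$ is a Laurent polynomial in $Y$ whose poles have no higher order than those of $E$. Since $E'\in\K_1(E)$, it is a polynomial of degree at most $1$ in $E$.
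\end{proof}

\subsection{Proofs of the main statements}

\begin{proof}[Proof of Theorem~B]
Let $F_0$ be the canonical product formed with the poles of $f$, including a power of $z$ if the origin is a pole. If $f$ is entire, take $F_0=1$. Then $F_0$ has finite order and $F_1=fF_0$ is an entire function of infinite order. Thus (H) holds with $\Lambda(r)=r$, and Theorem~\ref{main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~A']
If $a\neq\infty$, replace $f$ by $1/(f-a)$, which again satisfies an equation of second order. We may thus assume that $a=\infty$.

Let $F_0$ be the Weierstrass product over the poles of $f$ in which the $j$-th primary factor has genus $\lceil2\log j\rceil$. The primary factor $W_p$ of genus $p$ satisfies $\log|W_p(u)|\leq2(2|u|)^{p+1}$. The poles of modulus greater than $2er$ therefore contribute $O(1)$ to $\log M(r,F_0)$. If $n_r$ denotes the number of the other poles, their contribution is at most $n_r\,r^{O(1+\log n_r)}$. By the assumption on $N(r,\infty)$, we conclude that $\log M(r,F_0)=O(\exp r^{c+1})$. Set $F_1=fF_0$.

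Suppose that the theorem fails. Then (H) holds with $\Lambda(r)=\exp(r^{c'})$ for every $c'\geq c+1$. By Theorem~\ref{main}, $f$ satisfies an equation
$$
f^{(m)}=\sum_{j<m}h_jf^{(j)},\qquad h_j\in\K_0 .
$$
Each $h_j$ satisfies an algebraic equation of first order, and so it has finite order by Gol'dberg's theorem. By the Poisson--Jensen formula, there are $c'\geq c+1$ and a set $X$ of finite measure such that $|h_j(z)|\leq\exp(|z|^{c'})$ for all $j$ and all large $z$ with $|z|\notin X$.

Apply Lemma~\ref{flat} with this set $X$ and with $\Lambda(r)=\exp(r^{c'})$. Along the resulting sequence $f^{(j)}/f=g^j(1+o(1))$. The linear equation then gives $|g(z_n)|=O(\Lambda(|z_n|))$. This is impossible, since the sequence is fast.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Apply Theorem~A' with $a=\infty$, and use the inequality $\log M(r,f)\leq3T(2r,f)$.
\end{proof}

\section{Appendix: some problems}

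\noindent $\bullet$ {\bf Solutions with many poles}. The assumption on the poles was used to find a flat sequence, and to find discs without poles at the border. It cannot simply be dropped from our analysis. The function $\wp(e^z)$ satisfies an equation of second order, and its rescaled limits are elliptic functions rather than trigonometric polynomials. By Theorem~A', a counterexample to Bank's conjecture would have $N(r,a)\neq O(\exp r^c)$ for every $a$ and every $c$. To exclude it, one would need an analogue of Section~5 with two approximate periods.

\medskip
\noindent $\bullet$ {\bf Equations of higher order}. For an equation of order $n$, the equation induced on $\{f=\infty\}$ has order $n-1$ in $g$. When $n\geq3$, the derivative $g'$ is no longer determined by $z$ and $g$, and the finite list of monomials in Lemma~\ref{newton} is lost. It would be interesting to know whether the time estimate of Proposition~\ref{time} still forces a suitable frequency to vary slowly in this case.

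\end{document}
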